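\documentclass[11pt]{amsart}
\usepackage{amsmath, amssymb, amsthm}

\numberwithin{equation}{section}

\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}

\theoremstyle{remark}
\newtheorem{defn}[equation]{Definition}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\av}{av}

\begin{document}

\title[Planar monomials in large characteristic]{Planar monomials over finite fields of large characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
A function $f\colon\F_q\to\F_q$ is planar if $c\mapsto f(c+a)-f(c)$ permutes $\F_q$ whenever $a\ne 0$.
We classify the planar monomials over every finite field whose characteristic $p$ exceeds an absolute constant:
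as functions, they all have the form $c\mapsto c^{p^i+p^j}$.
No restriction is placed on the degree of the monomial or on the degree of the field over $\F_p$.
Thus the Dembowski--Ostrom conjecture for monomials is true in all but finitely many characteristics.
\end{abstract}

\maketitle

\section{Introduction}

Let $p$ be an odd prime and let $q=p^r$ with $r\ge 1$.
A function $f\colon\F_q\to\F_q$ is called \textit{planar}, or \textit{perfect nonlinear}, if
$c\mapsto f(c+a)-f(c)$ permutes $\F_q$ for all $a\in\F_q^*$.
Dembowski and Ostrom \cite{DO} introduced these functions in order to describe certain projective planes,
and they have since found uses in coding theory and cryptography.
We are concerned with monomials $x^t$ with $t>0$, whose planarity depends only on the class of $t$ modulo $q-1$.

\stepcounter{equation}
\stepcounter{equation}
Two families of planar monomials over $\F_q$ are known \cite{CM}, namely those with
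\begin{enumerate}
\item[(1.1)] $t\equiv p^i+p^j\pmod{q-1}$, where $r/\gcd(i-j,r)$ is odd; \,or
\item[(1.2)] $p=3$ and $t\equiv 3^j(3^i+1)/2\pmod{q-1}$, where $\gcd(i,2r)=1$.
\end{enumerate}
This list is conjectured to be complete; for $p>3$ that assertion is the monomial case of the Dembowski--Ostrom conjecture.
Zieve \cite{Z}, extending work of Leducq \cite{Le} and of Hernando, McGuire and Monserrat \cite{HMM},
proved the conjecture for exponents satisfying $(t-1)^4\le q$.
For unrestricted $t$ it has been proved when $r=1$ \cite{Jo}, when $r=2$ \cite{C}, when $r=3$ \cite{BCV},
when $r=4$ and $p>3$ \cite{CL}, and when $r$ is a power of $2$ and $p>5$ \cite{BB}.
It has also been checked by computer for $q\le 2^{30}$ \cite{BF}.
We remove the hypothesis on $t$ from Zieve's theorem in all but finitely many characteristics:

\begin{thm}\label{main}
There is an absolute constant $p_0$ with the following property.
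For every prime $p\ge p_0$ and all positive integers $r$ and $t$,
the monomial $x^t$ is planar on $\F_{p^r}$ if and only if \emph{(1.1)} holds.
\end{thm}

To our knowledge, there was previously no odd prime $p$ for which the conjecture was known for all $r$,
and no $r$ other than $3$ and the powers of $2$ for which it was known for infinitely many $p$.
Theorem~\ref{main} falls short of the full conjecture, which would allow $p_0=5$ and would also cover $p=3$.
We prove nothing new for $p<p_0$.
Moreover, the last step of our proof is a compactness argument, and we do not obtain a numerical value for $p_0$.

We deduce Theorem~\ref{main} from a statement about digits.
For an integer $e$, let $s_p(e)$ be the sum of the base-$p$ digits of the least nonnegative residue of $e$ modulo $p^r-1$.

\begin{thm}\label{digits}
There is an absolute constant $p_0$ with the following property.
Suppose that $p\ge p_0$, that $t\equiv 2\pmod{p-1}$ and $\gcd(t,p^r-1)=2$, and that
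\begin{equation}\label{bb}
s_p(et)\le s_p(e)+\frac{r(p-1)}2\quad\text{ for all $e\in\Z$.}
\end{equation}
Then $t\equiv p^i+p^j\pmod{p^r-1}$ for some $i,j\ge 0$.
\end{thm}

The closest earlier work is that of Beierle and Beyne \cite{BB}.
They derived \eqref{bb} from planarity, and proposed a conjecture on digit sums which would classify the planar monomials for $p>5$.
When $r$ is a power of $2$ they exhibited integers $e$ violating \eqref{bb}.
We find such $e$ indirectly.
Inequality \eqref{bb} says that a certain lattice of rank $2r$ avoids a certain region, and a rescaling of this lattice is isometric to its dual.
The main new idea is that, because of this self-duality, a linear functional which obstructs one way of reaching the region
is itself a direction along which the region can be reached.
This forces $t$ to satisfy a congruence of bounded complexity, uniformly in $r$.
What remains is a question about group rings in which $p$ no longer appears, and we answer it exactly.

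Section 2 collects the known results that we need.
In Section 3 we produce the congruence for $t$, and in Section 4 we solve the problem about group rings.
Theorems~\ref{main} and \ref{digits} are proved in Section 5.

\section{Background results}

We first record what we use about planar monomials.

\begin{prop}\label{known}
If $x^t$ is planar on $\F_{p^r}$, then $t\equiv 2\pmod{p-1}$, $\gcd(t,p^r-1)=2$, and \eqref{bb} holds.
The monomial $x^{p^i+p^j}$ is planar on $\F_{p^r}$ if and only if $r/\gcd(i-j,r)$ is odd.
\end{prop}

\begin{proof}
A planar monomial on $\F_{p^r}$ is planar on $\F_p$, so the congruence is Johnson's theorem \cite{Jo}.
The equation $(c+1)^t=c^t$ has $\gcd(t,p^r-1)-1$ solutions, and planarity requires it to have exactly one.
Inequality \eqref{bb} is \cite[Cor.~1.3]{BB}, and the last assertion is from \cite{CM}.
\end{proof}

Next we need some facts about Gaussian sums over lattices.
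We write $\langle\cdot,\cdot\rangle$ and $|\cdot|$ for the Euclidean inner product and norm,
$\Lambda^*$ for the dual of a lattice $\Lambda$, and $\rho(X):=\sum_{z\in X}e^{-\pi|z|^2}$.
Parts (a)--(c) of the next lemma are standard (see \cite{Ba}),
and part (d) is a special case of an inequality of Regev and Stephens-Davidowitz \cite{RS}.
The proofs are short, so we recall them.

\begin{lemma}\label{gauss}
Let $\Lambda$ be a lattice of full rank in $\R^n$, and put $f(\theta):=\rho(\Lambda+\theta)/\rho(\Lambda)$.
Then, for all $\theta\in\R^n$,
\begin{enumerate}
\item[(a)] $f(\theta)=\rho(\Lambda^*)^{-1}\sum_{z\in\Lambda^*}e^{-\pi|z|^2}\cos 2\pi\langle\theta,z\rangle$;
\item[(b)] $f(\theta)\ge e^{-\pi|\theta|^2}$;
\item[(c)] $\sum_{z\in\Lambda+\theta}e^{-\pi|z|^2/4}\le 2^n\rho(\Lambda)$;
\item[(d)] $f(2\theta)\ge f(\theta)^4$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) is Poisson summation, and (b) follows by pairing $z\in\Lambda$ with $-z$.
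Poisson summation also bounds the sum in (c) by
$2^n\operatorname{covol}(\Lambda)^{-1}\rho(2\Lambda^*)\le 2^n\operatorname{covol}(\Lambda)^{-1}\rho(\Lambda^*)=2^n\rho(\Lambda)$.
For $\Gamma\in\Lambda/2\Lambda$ put $g_\Gamma(x):=\sum_{z\in\Gamma}e^{-\pi|z+x|^2/2}$.
The substitution $(z,z')\mapsto(z+z',z-z')$ gives
\[
\rho(\Lambda+x)\rho(\Lambda+y)=\sum_\Gamma g_\Gamma(x+y)\,g_\Gamma(x-y).
\]
Taking $(x,y)$ to be $(\theta,\theta)$, $(2\theta,0)$ and $(0,0)$, and applying Cauchy--Schwarz, we get
$\rho(\Lambda+\theta)^4\le\rho(\Lambda+2\theta)\rho(\Lambda)^3$, which is (d).
\end{proof}

The following is a weak form of the Erd\H{o}s--Tur\'an inequality \cite[Ch.~1]{Mo}.

\begin{lemma}\label{ET}
For each $\eps>0$ there is a constant $C$ as follows.
If a probability measure $\nu$ on $[0,1)$ satisfies $\bigl|\int e^{2\pi i\ell y}\,d\nu(y)\bigr|<1/C$ for all integers $1\le\ell\le C$,
then the measure of each subinterval of $[0,1)$ differs from its length by at most $\eps$.
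\end{lemma}

Finally we fix notation for the group ring of a finite cyclic group $G$, written additively.
We write $x\in\R[G]$ as $\sum_{i\in G}x_iT^i$, so that $(xy)_i=\sum_j x_{i-j}y_j$, and we identify real numbers with multiples of $T^0$.
Put
\[
J:=\sum_{i}T^i,\qquad \bar x:=\sum_i x_{-i}T^i,\qquad \Sigma x:=\sum_i x_i,\qquad \av x:=\frac{\Sigma x}{\#G}.
\]
The floor $\lfloor x\rfloor$, the fractional part $\{x\}$, and inequalities between elements of $\R[G]$ are all taken coefficientwise.
We view $\R[G]$ and $\R[G]^2$ as Euclidean spaces by means of the coefficients, and on both we put $\|z\|:=|z|/\sqrt{\#G}$.

\section{A short congruence for the exponent}

In this section $p$, $r$ and $t$ satisfy $t\equiv 2\pmod{p-1}$ and \eqref{bb}, and we put $G:=\Z/r\Z$ and $N:=p^r-1$.
``Large $p$'' always means larger than an absolute constant, and implied constants are absolute.
The map $u\mapsto u(p):=\sum u_ip^i$ is a ring homomorphism from $\Z[G]$ onto $\Z/N\Z$, with kernel $(p-T)\Z[G]$.
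Our goal is the following result.

\begin{prop}\label{short}
There is an absolute constant $C$ such that, if $p$ is large, then $\ell t\equiv b(p)\pmod N$
for some integer $\ell$ with $1\le \ell\le C$ and some $b\in\Z[G]$ with $|b|\le C$.
\end{prop}

We begin by restating \eqref{bb}.  Put
\[
\lambda:=(p-T)^{-1}=\frac1N\sum_{i=0}^{r-1}p^{r-1-i}T^i,
\]
so that $\lambda$ has positive coefficients and $\Sigma\lambda=1/(p-1)$.  Define the lattice
\[
L:=\{(\lambda u,\lambda v)\colon u,v\in\Z[G],\ v(p)\equiv t\,u(p)\ (\mathrm{mod}\ N)\}\subset\R[G]^2.
\]
Let $u\in\Z[G]$, and let the coefficients of $u'$ be the base-$p$ digits of the least nonnegative residue of $u(p)$.
Then $\lambda u-\lambda u'\in\Z[G]$ and $0\le\lambda u'<J$, so $\Sigma\{\lambda u\}=s_p(u(p))/(p-1)$.
Hence \eqref{bb} says that
\begin{equation}\label{ineq}
\av\{y\}\le\av\{x\}+\tfrac12\quad\text{ for all $(x,y)\in L$.}
\end{equation}
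Also $(J,2J)/(p-1)\in L$, since $t\equiv 2\pmod{p-1}$.

The next lemma shows that a self-dual lattice comes close to all points of a large subspace.
Its last step, in which independent samples are added together, is Maurey's empirical method \cite{Pi}.

\begin{lemma}\label{selfdual}
Let $\Lambda\subset\R^n$ be a lattice of full rank with $\Lambda^*=\Omega\Lambda$ for some orthogonal map $\Omega$.
Then there is a subspace $W$, stable under all orthogonal maps which preserve $\Lambda$, such that $\Omega W^\perp\subseteq W$
and such that, for each integer $k\ge1$, every $z\in W$ with $|z|\le k\sqrt n$ lies within distance $3k^{3/4}\sqrt n$ of $\Lambda$.
\end{lemma}

\begin{proof}
Let $Z$ be a random point of $\Lambda$ which equals $z$ with probability $e^{-\pi|z|^2}/\rho(\Lambda)$.
Let $S$ be the positive semidefinite operator with $\langle\theta,S\theta\rangle=2\pi\,\E\langle\theta,Z\rangle^2$.
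By Lemma~\ref{gauss}(a),
\[
M(\theta):=\E\, e^{2\pi\langle\theta,Z\rangle}=e^{\pi|\theta|^2}f(\theta)=e^{\pi|\theta|^2}\,\E\cos2\pi\langle\theta,\Omega Z\rangle .
\]
Comparing terms of degree two in $\theta$ gives $S+\Omega S\Omega^{-1}=I$.
Thus $Sw=\kappa w$ implies $S\Omega w=(1-\kappa)\Omega w$.
Let $W$ be the span of the eigenvectors of $S$ with eigenvalue at least $\frac12$.
Then $\Omega W^\perp\subseteq W$, and $W$ is stable under the orthogonal maps preserving $\Lambda$, because they commute with $S$.

Lemma~\ref{gauss}(d) gives $M(2\theta)\ge M(\theta)^4$.  Writing $\theta_W$ for the projection of $\theta$ to $W$, we deduce that
\[
\log M(\theta)\ge\lim_{j\to\infty}4^j\log M(2^{-j}\theta)=\pi\langle\theta,S\theta\rangle\ge\tfrac\pi2|\theta_W|^2 .
\]
Now let $w:=z/k$ and $\eta:=k^{-1/2}$, and consider
\[
\Phi(\theta):=\log M(\theta)-2\pi\langle\theta,w\rangle+\pi\eta|\theta|^2 .
\]
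Since $w\in W$ and $|w|^2\le n$, we have $\Phi(\theta)\ge\pi\eta|\theta|^2-2\pi n$, while $\Phi(0)=0$.
So $\Phi$ attains its minimum at some $\theta$ with $|\theta|^2\le 2n/\eta$.
Let $Z'$ be a random point of $\Lambda$ which equals $z'$ with probability proportional to $e^{-\pi|z'-\theta|^2}$.
The equation $\nabla\Phi(\theta)=0$ says that $\E Z'=w-\eta\theta$.
By Jensen's inequality and Lemma~\ref{gauss}(b),(c),
\[
\exp\bigl(\tfrac{3\pi}4\,\E|Z'-\theta|^2\bigr)\le\frac{2^n\rho(\Lambda)}{\rho(\Lambda-\theta)}\le 2^ne^{\pi|\theta|^2},
\]
so $\E|Z'-\E Z'|^2\le\E|Z'-\theta|^2\le 3n/\eta$.
The sum of $k$ independent copies of $Z'$ lies in $\Lambda$, and its expected squared distance from $z=kw$ is at most
$k^2\eta^2|\theta|^2+3kn/\eta\le 5k^{3/2}n$.
\end{proof}

\begin{lemma}\label{space}
There is a subspace $V$ of $\R[G]^2$ such that
\begin{enumerate}
\item[(a)] $(J,2J)\in V$, and $\av y=2\av x$ for all $(x,y)\in V$;
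\item[(b)] if $(x,y)\in V^\perp$ then $(\bar y,-\bar x)\in V$;
\item[(c)] for each $z\in V$ with $\|z\|\le1$ there is $z'\in L$ with $\|z-z'\|=O(p^{-1/8})$.
\end{enumerate}
\end{lemma}

\begin{proof}
The binomial series for $p^{-1/2}(1-T/p)^{-1/2}$ defines $\sigma\in\R[G]$ with $\sigma^2=\lambda$.
Multiplication by $\sigma$ has singular values between $(p+1)^{-1/2}$ and $(p-1)^{-1/2}$.
Put $\Lambda:=\sigma^{-1}L$ and $\Omega(x,y):=(\bar y,-\bar x)$.
If $(\sigma u,\sigma v)$ and $(\sigma u',\sigma v')$ lie in $\Lambda$,
then the inner product of the first with $\Omega(\sigma u',\sigma v')$ is the coefficient of $T^0$ in $\lambda(uv'-vu')$.
This is an integer, because $(uv'-vu')(p)\equiv0\pmod N$.  So $\Omega\Lambda\subseteq\Lambda^*$.
The pairs $(u,v)$ in the definition of $L$ form a sublattice of index $N$ in $\Z[G]^2$, and multiplication by $\lambda$ on $\R[G]$ has determinant $1/N$.
Hence $\Lambda$ has covolume $1$, and $\Omega\Lambda=\Lambda^*$.

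Let $W$ be given by Lemma~\ref{selfdual}.  It is stable under multiplication by $T$, so it is an $\R[G]$-module.
If $z\in W$ and $\|z\|\le1$, then Lemma~\ref{selfdual} applies to $\sigma^{-1}z\in W$ with $k=\lceil\sqrt{p+1}\,\rceil$.
On multiplying by $\sigma$ we find that (c) holds for $W$.

Let $W_0:=(1-J/r)W$ be the set of $(x,y)\in W$ with $\Sigma x=\Sigma y=0$, and put $V:=W_0\oplus\R(J,2J)$.
Then (a) is clear, and (c) holds because $(J,2J)/(p-1)\in L$.
Any element of $V^\perp$ is the sum of a multiple of $(2J,-J)$ and a pair in $W^\perp$ whose two components have coefficient sum zero.
The map $\Omega$ sends the former into $\R(J,2J)$ and the latter into $W_0$, which proves (b).
\end{proof}

We now use \eqref{ineq} twice.  The first application excludes a certain sign pattern from $V$.

\begin{lemma}\label{signs}
Put $R:=10^{14}$.  If $p$ is large, then there is no $(x,y)\in V$ with $\|(x,y)\|\le R$ such that
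$|x_i|\le\frac1{10}$ and $-R\le y_i\le-\frac12$ for at least $0.9r$ indices $i$.
\end{lemma}

\begin{proof}
Given such a pair, put $z:=\frac1{20R}(x+\frac18J,\,y+\frac14J)$, so that $z\in V$ and $\|z\|\le1$.
At each of the indices in question, the first component of $z$ lies in $[\frac1{800R},\frac1{80}]$ and the second lies in $[-\frac1{20},-\frac1{80R}]$.
So for large $p$, Lemma~\ref{space}(c) gives $(x',y')\in L$ with $0<x'_i<\frac1{10}$ and $-\frac1{10}<y'_i<0$ for at least $0.89r$ indices.
Then $\av\{y'\}-\av\{x'\}\ge0.89\cdot0.8-0.11>\frac12$, contrary to \eqref{ineq}.
\end{proof}

The second application excludes points of $L$ whose first component is small and whose second component looks uniformly distributed modulo $1$.

\begin{lemma}\label{uniform}
Put $\eps:=10^{-9}$.  If $p$ is large, then there is no $(x^0,y^0)\in L$ such that
\begin{enumerate}
\item[(a)] $x^0\ge\eps J$;
\item[(b)] $\av\{y^0\}\ge\av x^0+\frac12-16\eps$; \,and
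\item[(c)] for $\delta=10^{-3}$ and for $\delta=10^{-8}$, at most $8\delta r$ of the numbers $g_i:=1-\{y^0_i\}$ satisfy $g_i\le\delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that there is such a point.  Put $g'_i:=\frac12\max(g_i,10^{-8})$ and
\[
K:=\{(x,y)\in\R[G]^2\colon 0\le x_i\le10^{-4}\text{ and }|y_i|\le g'_i\text{ for all }i\}.
\]
Let $K'$ be the set of points at $\|\cdot\|$-distance at most $\eps^2$ from $K$.  We claim that
\begin{equation}\label{claim}
\av x\le10^{-6}\quad\text{ for all $(x,y)\in V\cap K'$.}
\end{equation}
Given such $(x,y)$, choose $(x^1,y^1)\in K$ and $(x^2,y^2)\in L$, each at $\|\cdot\|$-distance at most $\eps^2$ from $(x,y)$.
For large $p$ this is possible by Lemma~\ref{space}(c).
Call $i$ good if $g_i>10^{-8}$ and both $|x^2_i-x^1_i|$ and $|y^2_i-y^1_i|$ are less than $\eps$.
The number of other indices is at most $(8\cdot10^{-8}+4\eps^2)r\le10^{-7}r$.
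If $i$ is good then $x^0_i+x^2_i>0$ and $\{y^0_i\}+y^2_i<1$.
Since $\{a\}\le a$ for $a\ge0$ and $\{a\}\ge a$ for $a<1$, it follows that
\[
\{y^0_i+y^2_i\}-\{x^0_i+x^2_i\}\ge\{y^0_i\}-x^0_i+y^1_i-x^1_i-2\eps .
\]
For the other indices this inequality fails by at most $3$.
We average over $i$, apply \eqref{ineq} to $(x^0+x^2,y^0+y^2)$, and use (b), to obtain $\av(y^1-x^1)\le18\eps+3\cdot10^{-7}$.
On the other hand, $\av(y^1-x^1)\ge\av(y-x)-2\eps^2=\av x-2\eps^2$ by Lemma~\ref{space}(a).  This proves \eqref{claim}.

The set $K'$ is compact and convex, and has $0$ in its interior.
By the Hahn--Banach theorem, the functional $(x,y)\mapsto\av x$ on $V$ extends to a linear functional on $\R[G]^2$ which is at most $10^{-6}$ on $K'$.
Write the extension as $\frac1r(\langle a,x\rangle+\langle a',y\rangle)$.
Then $(a-J,a')\in V^\perp$, and computing the maximum of the extension on $K'$ gives
\[
\frac1r\sum_i\bigl(10^{-4}\max(a_i,0)+g'_i|a'_i|\bigr)+\eps^2\|(a,a')\|\le10^{-6}.
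\]
In particular $\|(a,a')\|\le10^{12}$, so at most $0.01r$ indices have $a_i<-10^{13}$.
At most $0.02r$ indices have $a_i>\frac12$, and at most $0.02r$ have both $g_i>10^{-3}$ and $|a'_i|>\frac1{10}$.
By (c), at most $0.008r$ have $g_i\le10^{-3}$.
So $|a'_i|\le\frac1{10}$ and $-10^{13}\le a_i\le\frac12$ for at least $0.9r$ indices.
But $(-\overline{a'},\,\bar a-J)\in V$ by Lemma~\ref{space}(b), and this contradicts Lemma~\ref{signs}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{short}]
Put $\eps:=10^{-9}$ and $h:=\lceil\eps p\rceil$.
Choose $u\in\Z[G]$ at random, so that the $u_j-h$ are independent and geometrically distributed on $\{0,1,2,\dots\}$ with mean $h$.
For real $\alpha$ we then have
\begin{equation}\label{geom}
\bigl|\E\, e^{2\pi i\alpha u_j}\bigr|^{-2}=1+4h(h+1)\sin^2\pi\alpha .
\end{equation}
The point $(x^0,y^0):=(\lambda u,t\lambda u)$ lies in $L$ and satisfies $x^0\ge\eps J$.
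For large $p$ we have $\E\av x^0=2h/(p-1)\le3\eps$.
All coefficients of $\{y^0\}$ have the same distribution $\nu$.

Suppose that the $\nu$-measure of every subinterval of $[0,1)$ is within $\eps$ of its length.
Then $\av x^0+\frac12-\av\{y^0\}$ has expectation at most $4\eps$, and it is nonnegative by \eqref{ineq}.
For $\delta\ge\eps$, the expected number of $i$ with $1-\{y^0_i\}\le\delta$ is at most $2\delta r$.
By Markov's inequality, each of the three conditions in (b) and (c) of Lemma~\ref{uniform} fails with probability at most $\frac14$.
So some $u$ satisfies all of them, which is impossible for large $p$.

Lemma~\ref{ET} therefore gives an absolute constant $C_1$ and an integer $1\le\ell\le C_1$ with $|\E\, e^{2\pi i\ell y^0_0}|\ge1/C_1$.
Write $\ell t\lambda=w+\gamma$ with $w\in\Z[G]$ and all $|\gamma_j|\le\frac12$.  By \eqref{geom},
\[
C_1^2\ge\prod_j\bigl(1+4h(h+1)\sin^2\pi\gamma_j\bigr)\ge16h^2|\gamma|^2 .
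\]
Now $b:=(p-T)\gamma=\ell t-(p-T)w$ lies in $\Z[G]$ and satisfies $b(p)\equiv\ell t\pmod N$.
Also $|b|\le(p+1)|\gamma|\le C_1/\eps$.
\end{proof}

\section{A problem in the group ring}

In this section we solve the problem which arises from \eqref{ineq} on letting $p$ tend to infinity.

\begin{prop}\label{exact}
Let $G$ be a finite cyclic group, and let $\beta$ be an invertible element of $\Q[G]$ with $\Sigma\beta=2$.  Suppose that
\begin{equation}\label{cont}
\av\{\beta x\}\le\av\{x\}+\tfrac12
\end{equation}
for every $x\in\R[G]$ such that neither $x$ nor $\beta x$ has an integer coefficient.
Then $\beta=T^i+T^j$ for some $i,j\in G$.
\end{prop}

We will work mostly with the inverse of $\beta$.
For a real number $a\notin\frac12+\Z$, let $[a]$ be the nearest integer to $a$, so that $[-a]=-[a]$.
We apply this notation coefficientwise; thus $[x]$ is defined when no coefficient of $x$ lies in $\frac12+\Z$.

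\begin{defn}
An element $\mu\in\R[G]$ is \textit{admissible} if
\begin{equation}\label{adm}
\Sigma[\mu v]\ge\Sigma\lfloor v\rfloor-\tfrac12\Sigma v
\end{equation}
for all $v\in\R[G]$ such that $[\mu v]$ is defined.
\end{defn}

It suffices to verify \eqref{adm} for a dense set of $v$,
since neither $[\mu v]$ nor $\lfloor v\rfloor$ changes when the coefficients of $v$ are increased slightly.
Since $\Sigma[\mu v]$ is an integer, \eqref{adm} implies that
\begin{equation}\label{adm2}
\Sigma[\mu v]\ge\Sigma\lfloor v\rfloor\quad\text{ if }\,\Sigma v<2 .
\end{equation}

\begin{lemma}\label{top}
Let $\mu\in\R[G]$ be admissible.  Put $c:=\max_j|\mu_j|$, and let $A:=\{j\colon\mu_j=c\}$ and $B:=\{j\colon\mu_j=-c\}$.  Then either
\begin{enumerate}
\item[(i)] $c=\frac12$ and $\#A=\#B+1$; \,or
\item[(ii)] $c>\frac12$ and there is $g\in G$ with $A+g=B$ and $B+g=A$.
\end{enumerate}
\end{lemma}

\begin{proof}
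Let $s$ be a positive non-integer such that $[s\mu]$ is defined.  Taking $v=s$ and $v=-s$ in \eqref{adm} gives
\[
\lfloor s\rfloor-\tfrac s2\le\Sigma[s\mu]\le\lfloor s\rfloor+1-\tfrac s2 .
\]
So $\Sigma[s\mu]$ is $0$ when $0<s<1$, and is $1$ when $1<s<2$.  In particular $c\ge\frac12$.
For $s$ slightly larger than $1/(2c)$ we have $\Sigma[s\mu]=\#A-\#B$.
Hence (i) holds if $c=\frac12$.  From now on assume that $c>\frac12$, so that $n:=\#A=\#B$ is positive.

Fix $a\in A$, and put $w:=\sum_{b\in B}T^{a-b}$ and $\zeta:=\mu w$.
Then $\zeta_j=\sum_{b\in B}\mu_{j-a+b}$, and in particular $\zeta_a=-cn$.
Suppose that $\zeta_j<cn$ for all $j\in B$.
Choose $\kappa\in(0,cn)$ such that $\kappa>\zeta_j$ for all $j\in B$ and $\kappa\ne-\zeta_j$ for all $j\in A$.
For small $\eta>0$ put
\[
v:=\frac1{2c}+\eta\Bigl(w+\frac\kappa c\Bigr).
\]
Then $\lfloor v\rfloor=0$ and $\Sigma v<2$.
The coefficient $(\mu v)_j$ equals $\frac12+\eta(\zeta_j+\kappa)$ for $j\in A$, equals $-\frac12+\eta(\zeta_j-\kappa)$ for $j\in B$,
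and lies in $(-\frac12,\frac12)$ otherwise.
It rounds to $-1$ for all $j\in B$ and to $0$ for $j=a$.  So $\Sigma[\mu v]\le(n-1)-n<0$, contradicting \eqref{adm2}.

Thus for each $a\in A$ there is $b\in B$ for which the corresponding $\zeta_b$ equals $cn$; this means that $B+(b-a)=A$.
In particular we may fix $g$ with $B+g=A$.
For any $a\in A$ and its corresponding $b$, translation by $a+g-b$ preserves $B$, so that $a+g=b+(a+g-b)$ lies in $B$.
Hence $A+g=B$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{exact}]
We use induction on $\#G$.
First we show that $\beta\in\Z[G]$.  Let $\ell$ be the least common denominator of the coefficients of $\beta$.
For $u\in\Z[G]$, apply \eqref{cont} to $x=u+sJ$ with $0<s<1/(2\ell)$, and let $s$ tend to $1/(2\ell)$.
This gives $\av\{\beta u\}\le(\ell-1)/(2\ell)$.
If the coefficients of $u$ are chosen independently and uniformly from $\{0,1,\dots,\ell-1\}$,
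then each coefficient of $\beta u$ is uniformly distributed on $\ell^{-1}\Z/\Z$, so the mean of $\av\{\beta u\}$ is exactly $(\ell-1)/(2\ell)$.
Hence equality holds for every such $u$, and $u=0$ yields $\ell=1$.

Put $\mu:=\beta^{-1}$, so that $\Sigma\mu=\frac12$.
Suppose that $v$ has no integer coefficient and that $[\mu v]$ is defined, and let $x:=\frac12J-\mu v$.
Then $\{x\}=\frac12J-\mu v+[\mu v]$ and $\{\beta x\}=J-v+\lfloor v\rfloor$, so \eqref{cont} becomes \eqref{adm}.
Therefore $\mu$ is admissible, and we can apply Lemma~\ref{top}.

\smallskip
\textit{Suppose that $\mu$ satisfies} (i).
It suffices to show that $\beta\ge0$, since $\beta$ has integer coefficients with sum $2$.
Assume instead that $\beta_{-k}<0$ for some $k$.
For small $\delta>0$ the element $\beta(T^k+\delta J)$ has negative coefficient at $T^0$.
So a small positive multiple $x$ of $T^k+\delta J$ satisfies $0<x<J$ and $\beta x<J-1$, strictly in every coefficient.
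For small $\eta>0$ put $v:=1+\eta(J-1-\beta x)$.  Then $\Sigma\lfloor v\rfloor=1$ and $\Sigma v<2$.  But
\[
\mu v=(1-\eta)\mu+\eta\bigl(\tfrac12J-x\bigr)
\]
has all its coefficients in $(-\frac12,\frac12)$, which contradicts \eqref{adm2}.

\smallskip
\textit{Suppose that $\mu$ satisfies} (ii).  We will derive a contradiction.
Every odd multiple of $g$ interchanges $A$ and $B$, so $g$ has even order.  Let $m$ be the element of order $2$ in $G$.
By applying \eqref{cont} to those $x$ with $T^mx=x$, we see that the image of $\beta$ in $\Q[G/\langle m\rangle]$ satisfies the hypotheses of the proposition.
By induction, after multiplying $\beta$ by a power of $T$ we may assume that this image is $1+T^k$.
Since it is invertible, the order $n$ of $k$ in $G/\langle m\rangle$ is odd, and the image of $\mu$ is $\frac12\sum_{i=0}^{n-1}(-1)^iT^{ik}$.
Let $H$ be the preimage of $\langle k\rangle$ in $G$, which has order $2n$.  Then
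\begin{equation}\label{pairs}
\mu_j+\mu_{j+m}=\pm\tfrac12\ \text{ for $j\in H$,}\qquad \mu_j+\mu_{j+m}=0\ \text{ for $j\notin H$.}
\end{equation}
Write $\mu=\mu'+\mu''$, where $\mu'$ is supported on $H$ and $\mu''$ is supported outside $H$.  Thus $T^m\mu''=-\mu''$.
For $v\in\R[H]$ the elements $\mu'v$ and $\mu''v$ have disjoint supports, and $\Sigma[\mu''v]=0$ whenever this sum is defined.
As $[\mu v]$ is defined for a dense set of $v\in\R[H]$, it follows that $\mu'$ is an admissible element of $\R[H]$.

Apply Lemma~\ref{top} to $\mu'$, and let $A',B'\subseteq H$ be the resulting sets.
If (ii) held for $\mu'$ with the element $g'\in H$, then $ng'\in\{0,m\}$ would interchange $A'$ and $B'$.
Then $A'+m=B'$, contrary to \eqref{pairs}.
So $\mu'$ satisfies (i), and the set $D:=A'\cup B'$ has $2\#A'-1$ elements.
Since $\mu$ has a coefficient of absolute value greater than $\frac12$, we have $\mu''\ne0$.

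For $j\in D$ we have $\mu_j=\pm\frac12$ and $|\mu_{j+m}|\le\frac12$, so \eqref{pairs} forces $\mu_{j+m}=0$.
Choose a small $\delta>0$ such that $[(1-\delta)\mu'']$ is defined, and put $v_0:=1+\delta T^m$.
Then $\mu v_0$ agrees with $\mu$ on $D$, has coefficients in $(-\frac12,\frac12)$ on $H\setminus D$, and agrees with $(1-\delta)\mu''$ outside $H$.

Now let $w\ge0$ be supported outside $H$.
For $j\in D$, the coefficient $(\mu w)_j=(\mu''w)_j$ is a nonzero linear form in $w$, so we can choose $w$ with $(\mu w)_j\ne0$ for all $j\in D$.
Replacing $w$ by $T^mw$ changes all of these signs.  Hence we may assume that $(\mu w)_j<0$ for at least $\#A'$ indices $j\in D$.
For small $\eta>0$ put $v:=v_0+\eta w$.
The indices outside $D$ contribute a total of $0$ to $\Sigma[\mu v]$, so
\[
\Sigma[\mu v]=\#A'-\#\{j\in D\colon(\mu w)_j<0\}\le0 .
\]
Since $\Sigma\lfloor v\rfloor=1$ and $\Sigma v<2$, this contradicts \eqref{adm2}.
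\end{proof}

\section{Proof of Theorems~\ref{main} and \ref{digits}}

Theorem~\ref{main} follows at once from Theorem~\ref{digits} and Proposition~\ref{known}, so it remains to prove Theorem~\ref{digits}.
Suppose that it is false.  Then there is a sequence of counterexamples $(p_n,r_n,t_n)$ with $p_n\to\infty$.
Let $G_n$, $N_n$, $\lambda_n$ and $L_n$ be the associated objects from Section 3.
By Proposition~\ref{short}, after passing to a subsequence there are a positive integer $\ell$ and nonzero integers $c_1,\dots,c_d$,
all independent of $n$, such that
\[
\ell t_n\equiv b_n(p_n)\pmod{N_n},\qquad\text{where }\, b_n=\sum_{j=1}^dc_jT^{k_{n,j}}
\]
for some distinct $k_{n,1},\dots,k_{n,d}\in G_n$.
Reducing modulo $p_n-1$ shows that $\sum c_j=2\ell$.  Put $\beta_n:=b_n/\ell$.

Suppose first that $(c_1,\dots,c_d)$ is $(2\ell)$ or $(\ell,\ell)$, and drop the subscript $n$ in this paragraph.
Then $t=p^i+p^j+e$ for some $i,j\ge0$ and some integer $e$ with $\ell e\equiv0\pmod N$.
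Since we have a counterexample, $e\not\equiv0\pmod N$, so every coefficient of $e\lambda$ lies in $\ell^{-1}\Z\setminus\Z$.
Choose a sign such that $\av\{\pm e\lambda\}\ge\frac12$, and put $k:=\lfloor p/(3\ell)\rfloor$.  The point
\[
(x,y):=\pm\bigl(\lambda,\,(T^i+T^j+e)\lambda\bigr)+\frac k{p-1}(J,2J)
\]
lies in $L$.  It differs from $(\frac1{3\ell}J,\,\pm e\lambda+\frac2{3\ell}J)$ by $O(1/p)$ in each coefficient.
Therefore $\av\{y\}-\av\{x\}\ge\frac12+\frac1{3\ell}-O(1/p)$, which contradicts \eqref{ineq} for large $n$.

So no $\beta_n$ has the form $T^i+T^j$.  We may assume that $p_n-1>2\ell$ for all $n$, and then every $\beta_n$ is invertible.
Indeed, otherwise a polynomial in $\Z[T]$ representing $b_n$ would be divisible by the cyclotomic polynomial $\Phi_m$ for some $m\mid r_n$.
Then $\Phi_m(p_n)$ would divide $\gcd(\ell t_n,N_n)$, whereas $\Phi_m(p_n)\ge p_n-1$ and $\gcd(\ell t_n,N_n)\le2\ell$.

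The plan is now to apply Proposition~\ref{exact} to one member of the sequence, and to transfer the resulting violation of \eqref{cont} to the later members.
For this we pass to a limiting subgroup of a torus, a standard device (compare \cite{La}).
Let $X_n$ be the subgroup of $(\R/\Z)^d$ generated by $(k_{n,j}/r_n)_{j}$, and let $R_n\subseteq\Z^d$ be its annihilator.
By a diagonal argument we may assume that each element of $\Z^d$ lies either in all but finitely many $R_n$ or in only finitely many.
The elements of the first kind form a subgroup $R$.
Since $R$ is finitely generated, after discarding finitely many terms we may assume that $R\subseteq R_n$ for all $n\ge1$.
The annihilator $X\subseteq(\R/\Z)^d$ of $R$ then contains every $X_n$.
The Fourier coefficients of the Haar probability measure on $X_n$ converge to those of the Haar probability measure on $X$.
Hence these measures converge weakly, and every point of $X$ is a limit of points of $X_n$.
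Applying this to the generator of $X_1$, we obtain integers $\theta_n$ with
\begin{equation}\label{approx}
\frac{\theta_nk_{n,j}}{r_n}\longrightarrow\frac{k_{1,j}}{r_1}\quad\text{ in $\R/\Z$, for $1\le j\le d$.}
\end{equation}

By Proposition~\ref{exact} there is $\xi\in\R[G_1]$ such that neither $\xi$ nor $\beta_1\xi$ has an integer coefficient and
\[
\Delta:=\av\{\beta_1\xi\}-\av\{\xi\}>\tfrac12 .
\]
For each $n$, choose $\omega\in[0,1)$ uniformly at random, and define $\phi\colon G_n\to G_1$ by
\[
\phi(i):=\Bigl\lfloor r_1\Bigl(\frac{\theta_ni}{r_n}+\omega\Bigr)\Bigr\rfloor\bmod r_1 .
\]
Each $\phi(i)$ is uniformly distributed on $G_1$.
Call $i$ good if $\phi(i-k_{n,j})=\phi(i)-k_{1,j}$ for all $j$.
By \eqref{approx}, the probability that $i$ is good tends to $1$ as $n\to\infty$, uniformly in $i$.
Define $x\in\R[G_n]$ by $x_i:=\xi_{\phi(i)}$.  Then $(\beta_nx)_i=(\beta_1\xi)_{\phi(i)}$ for every good $i$.

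Finally, put $u:=\lfloor(p_n-T)x/\ell\rfloor$ and $(x',y'):=(\ell\lambda_nu,\,b_n\lambda_nu)$, which is a point of $L_n$.
Each coefficient of $x'-x$ has absolute value at most $\ell/(p_n-1)$.
Since $y'=\beta_nx'$, each coefficient of $y'-\beta_nx$ is also $O(1/p_n)$.
The finitely many coefficients of $\xi$ and $\beta_1\xi$ are not integers, so the fractional part is continuous at each of them.  It follows that
\[
\E\bigl(\av\{y'\}-\av\{x'\}\bigr)\longrightarrow\Delta>\tfrac12\quad\text{ as $n\to\infty$.}
\]
This contradicts \eqref{ineq} for large $n$, and Theorem~\ref{digits} is proved.

\end{document}
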